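\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbb #1}}
\newcommand{\id}{{\mathbf 1}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Fractional decompositions and Hilbert's seventeenth problem
for the Weyl algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that every positive element of the first Weyl algebra,
or of a matrix algebra over it, becomes a sum of Hermitian squares
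when multiplied on both sides by a suitable non-zero polynomial.
This answers, for one degree of freedom, Schm\"udgen's question
on the non-commutative version of Hilbert's seventeenth problem.
We also describe all sums of Hermitian squares in the Weyl skewfield,
and we show that for universal enveloping algebras
the same question has a negative answer.
\end{abstract}

\section{Introduction}
\label{sec:1}

By Artin's solution \cite{Art27} of Hilbert's seventeenth problem,
a non-negative real polynomial becomes a sum of squares
after multiplication by a non-zero square.
Schm\"udgen \cite{Sch09} asked whether this remains true
for Weyl algebras and for universal enveloping algebras.

Let $\mc A=\mb C[x][\partial]$ be the first Weyl algebra,
with the antilinear involution $x^*=x$, $\partial^*=-\partial$.
An element $H=H^*$ is called \emph{positive} if $\int\bar\varphi\,H\varphi\,dx\geq0$
for all $\varphi\in C_c^\infty(\mb R)$.
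The question is whether every positive $H$ satisfies an identity
\begin{equation}\label{eq:artin}
B^*HB=C_1^*C_1+\dots+C_r^*C_r\,,\qquad B,C_j\in\mc A\,,\quad B\neq0\,.
\end{equation}
The factor $B$ cannot be omitted \cite{Wor70}.
The general results known to us are the strict Positivstellens\"atze
\cite{Sch05,Sch10,Nah10}, and \cite{Sch06} for enveloping algebras.
They assume a lower bound $H\geq\epsilon>0$
and a non-vanishing condition on the leading part of $H$.
We prove \eqref{eq:artin} for all positive $H$,
and we show that $B$ can be taken to be a real polynomial in $x$.

The point of view comes from the work of De Sole and Kac
on non-local Poisson structures \cite{DSK12}.
There a rational pseudodifferential operator is written as a fraction $AB^{-1}$
and is replaced by the relation which associates $AF$ to $BF$,
while membership in the image of the denominator is tested
by finitely many orthogonality conditions.
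In Section \ref{sec:2} we treat selfadjoint fractions in this way.
A denominator can then remove only finitely many negative directions
of a quadratic form, so \eqref{eq:artin} forces $H$ to have \emph{finite index}.
Our main result, Theorem \ref{th:main}, says that there is no other obstruction:
for a selfadjoint matrix $H$ over the skewfield $\mb C(x)(\partial)$,
$$
H \text{ is a sum of Hermitian squares}
\quad\Longleftrightarrow\quad
H \text{ has finite index}\,.
$$

In Section \ref{sec:3} we study a scalar operator near a point,
which may be an irregular singularity.
We prove that finiteness of the index on both sides of the point
gives an exact factorization $H=B^*B$ over formal Laurent series.
In Section \ref{sec:4} we combine these formal factorizations
into one identity with rational coefficients.

Some ingredients of these two sections are classical.
For the relation between the index and oscillation see \cite{Gla65,Cop71}.
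Making an integrand positive by adding a total derivative
goes back to Legendre and Jacobi,
and its matrix form is the method of storage functions, see \cite{WT98}.
These methods produce factorizations on each interval between singular points,
with coefficients which are in general transcendental.
The problem is to obtain rational coefficients.

Finally, in Section \ref{sec:5} we consider enveloping algebras.
The analogue of \eqref{eq:artin} holds for the $ax+b$ group,
but it fails for the group of motions of $\mb R^3$.
A counterexample is the central element
$$
(P\cdot J)^2\big(4(P\cdot J)^2-P\cdot P\big)\,,
$$
where $P$ is the momentum and $J$ is the angular momentum.
We do not decide the question for the Weyl algebras in two or more variables.

\section{Rational pseudodifferential operators and sums of squares}
\label{sec:2}

\subsection{Fractional decompositions}
\label{sec:2.1}

Let $\mc V$ be a differential field with derivation $\partial f=f'$
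and field of constants $\mb C$.
We assume that complex conjugation extends to an involutive automorphism
$f\mapsto\bar f$ of $\mc V$, commuting with $\partial$.

Recall that the ring $\mc V[\partial]$ is left and right Euclidean,
and that it has a skewfield of fractions
$\mc V(\partial)\subset\mc V((\partial^{-1}))$, see \cite{CDSK14}.
Any finite subset of $\mc V(\partial)$ has a common right denominator,
and a common left denominator.
A square matrix is \emph{non-degenerate} if it is invertible over $\mc V(\partial)$
or, equivalently, over $\mc V((\partial^{-1}))$.
Thus every $H\in\Mat_{\ell\times\ell}\mc V(\partial)$ has a
\emph{fractional decomposition} $H=AB^{-1}$,
where $A,B\in\Mat_{\ell\times\ell}\mc V[\partial]$ and $B$ is non-degenerate.
One may take $B$ to be a scalar operator.

The adjoint $(f\partial^n)^*=(-\partial)^n\circ\bar f$ extends to $\mc V(\partial)$
and, combined with transposition, to matrices.
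By a \emph{sum of squares} in a ring with involution
we mean a finite sum of elements $C^*C$.

In the rest of this section $\mc V=\mb C(x)$, with $\bar x=x$ and $\partial=d/dx$.
Note that for every matrix $C$ over $\mc V[\partial]$
there is a non-zero real polynomial $p$ such that $C\circ p$ has entries in $\mc A$.
Indeed, one can take a high power of a real common denominator of the coefficients.
In particular, $\mc V(\partial)$ is the skewfield of fractions of $\mc A$.

\subsection{Operators of finite index}
\label{sec:2.2}

For a finite set $Z\subset\mb R$, let $\mc T_Z=C_c^\infty(\mb R\setminus Z)$.
A differential operator over $\mc V$ acts on $\mc T_Z$
as soon as $Z$ contains the real poles of its coefficients.

\begin{definition}\label{def:index}
A selfadjoint $H\in\Mat_{\ell\times\ell}\mc V[\partial]$ has \emph{finite index} if,
for some such $Z$, the Hermitian form $\int\bar\varphi\cdot H\varphi\,dx$
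is non-negative on a subspace of finite codimension of $\mc T_Z^\ell$.
\end{definition}

This property is preserved when $Z$ is enlarged.
Positive elements of $\mc A$, and positive matrices over $\mc A$, have finite index.

\begin{lemma}\label{lem:index}
Let $B\in\Mat_{\ell\times\ell}\mc V[\partial]$ be non-degenerate.
\begin{enumerate}[(a)]
\item
If $Z$ is large enough, $B\mc T_Z^\ell$ has finite codimension in $\mc T_Z^\ell$.
\item
A selfadjoint $H\in\Mat_{\ell\times\ell}\mc V[\partial]$ has finite index
if and only if $B^*HB$ does.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $B^{-1}=CL^{-1}$, with $L$ scalar.
Then $BC=L\id$, so it suffices to prove (a) for $L$.
Let $Z$ contain the real poles of the coefficients of $B,C,L$
and the real zeros of the leading coefficient of $L$.
Let $I$ be a component of $\mb R\setminus Z$, and let $g\in C_c^\infty(I)$.
The solution of $L\varphi=g$ which vanishes near the left end of $I$
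coincides, near the right end, with a unique solution $\psi_g$ of $L\psi=0$ on $I$.
The linear map $g\mapsto\psi_g$ has finite rank,
and its kernel is $L\,C_c^\infty(I)$. This proves (a).

By (a), both images and preimages under $B$ of subspaces of finite codimension
have finite codimension. Part (b) follows.
\end{proof}

Let now $H=AB^{-1}$ be a selfadjoint rational operator.
As in \cite{DSK12}, we regard it as the relation between $BF$ and $AF$,
where $F\in\mc T_Z^\ell$.
Its quadratic form $\int\overline{BF}\cdot AF\,dx$
is then the form of the differential operator $B^*A=B^*HB$.
We say that $H$ has \emph{finite index} if $B^*A$ does.
Any two denominators have a common non-degenerate right multiple,
so by Lemma \ref{lem:index}(b) this does not depend on the decomposition.

\begin{theorem}\label{th:main}
\begin{enumerate}[(a)]
\item
A selfadjoint element of $\Mat_{\ell\times\ell}\mb C(x)(\partial)$
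is a sum of squares if and only if it has finite index.
\item
A selfadjoint $H\in\Mat_{\ell\times\ell}\mc A$ has finite index
if and only if there is a non-zero polynomial $p\in\mb R[x]$ such that
$pHp$ is a sum of squares in $\Mat_{\ell\times\ell}\mc A$.
In particular, such a polynomial exists whenever $H$ is positive.
\item
If $H\in\mc A$ is non-zero, selfadjoint and of finite index,
then its order is an even number $2n$,
and $p$ can be chosen so that $pHp$ is a sum of $n+1$ squares.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:examples}
Unlike in the commutative case, an identity \eqref{eq:artin}
does not imply that $H$ is positive.
The operator $H=-\partial^2+x^2-3$ has one negative eigenvalue, and
$$
xHx=(x\partial+x^2)^*(x\partial+x^2)\,.
$$
On the other hand, lower order terms do matter. The operator
$\partial^*x^2\partial-c=(x\partial+\frac12)^*(x\partial+\frac12)+\frac14-c$
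satisfies \eqref{eq:artin} only for $c\leq\frac14$,
by Lemma \ref{lem:formal}(a) below.
\end{remark}

\subsection{Reduction to scalar differential operators}
\label{sec:2.3}

We first show that $\partial$ is never needed in the denominators.
This is an analogue of the Cassels--Pfister theorem \cite{Cas64},
and we adapt its proof by lattice reduction (cf. \cite{Ger73}).

\begin{proposition}\label{prop:cassels}
Let $C\in\Mat_{r\times\ell}\mc V(\partial)$, and assume that $C^*C$
is a matrix differential operator.
Then $C^*C=C_1^*C_1$ for some $C_1\in\Mat_{r\times\ell}\mc V[\partial]$.
\end{proposition}
\begin{proof}
Let $R=\mc V[\partial]$.
For a right $R$-submodule $M$ of the space of columns $\mc V(\partial)^r$, let
$M^\#=\{v\,|\,u^*v\in R\text{ for all }u\in M\}$.
We call $M$ a lattice if it is finitely generated and spans $\mc V(\partial)^r$.
Since $R$ is a principal ideal domain, a lattice has the form $UR^r$
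with $U$ non-degenerate.
Its dual is $(U^*)^{-1}R^r$, so $M^{\#\#}=M$ for lattices.

Take $M=CR^\ell$. By assumption, $M\subset M^\#$.
Consider the lattices $\Lambda_1=M+R^r$ and $\Lambda=M+\Lambda_1^\#$.
Since $\Lambda_1^\#=M^\#\cap R^r$, we get
$$
\Lambda^\#=M^\#\cap(M+R^r)=M+(M^\#\cap R^r)=\Lambda\,.
$$
Hence, for any basis $U=(u_1,\dots,u_r)$ of $\Lambda$,
the matrix $G=U^*U$ is invertible over $R$.

For a column $u\neq0$, let $|u|$ be the maximal order of its entries.
In $\mc V$ a sum $\sum\bar f_if_i$ vanishes only if all the $f_i$ do,
so $u^*u$ has order $2|u|$.
Therefore $|u|\geq0$ for non-zero $u\in\Lambda$.
Choose the basis $U$ with $\sum|u_i|$ minimal.
Then the matrix $U_0$ formed by the leading coefficients of the $u_i$ is invertible.
Indeed, suppose that $U_0c=0$ with $c\in\mc V^r\setminus\{0\}$,
and let $|u_j|$ be maximal among the indices with $c_j\neq0$.
Replacing $u_j$ by $\sum_iu_ic_i\partial^{|u_j|-|u_i|}$ decreases the sum.

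Thus $U=U_1\Delta$, where $\Delta=\diag(\partial^{|u_i|})$,
and $U_1$ has order $0$ and leading coefficient $U_0$.
The $i$-th row of $G^{-1}=\Delta^{-1}(U_1^*U_1)^{-1}(\Delta^*)^{-1}$
has order at most $-|u_i|$.
It is a non-zero row of differential operators, so $|u_i|=0$.
Consequently $G$ has order $0$, that is, $G=U_0^*U_0$.
The basis $V=UU_0^{-1}$ of $\Lambda$ then satisfies $V^*V=\id$.
Since $M\subset\Lambda$, we have $C=VC_1$ with $C_1$ over $R$,
and the claim follows.
\end{proof}

In Theorem \ref{th:scalar} we will prove the following statement.
\begin{equation}\label{eq:scalar}
\parbox{0.82\textwidth}{\it
A non-zero selfadjoint element of $\mb C(x)[\partial]$ of finite index
has even order $2n$, and it is a sum of $n+1$ squares in $\mb C(x)[\partial]$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}, assuming \eqref{eq:scalar}]
Suppose that $H=\sum C_j^*C_j$,
and let $B$ be a common denominator of $H$ and of the $C_j$.
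Then $B^*HB=\sum(C_jB)^*(C_jB)$ has a non-negative form, so $H$ has finite index.

Conversely, let $H$ have finite index.
A Hermitian form over a skewfield of characteristic $0$ can be diagonalized,
so $T^*HT$ is diagonal for some non-degenerate $T$.
After multiplying $T$ on the right by a scalar operator,
we may assume that $T$ and $HT$ are differential operators.
Then $H=(HT)T^{-1}$ is a fractional decomposition,
hence $T^*HT$ has finite index, and so do its diagonal entries.
By \eqref{eq:scalar}, $T^*HT$ is a sum of squares, and therefore so is $H$.
This proves (a).

Let $H\in\Mat_{\ell\times\ell}\mc A$ have finite index.
By (a), $H=C^*C$, where $C$ is a column of $\ell\times\ell$ blocks.
By Proposition \ref{prop:cassels} we may take $C$ over $\mc V[\partial]$.
It remains to choose $p$ such that $C\circ p$ has entries in $\mc A$.
The converse in (b) follows from Lemma \ref{lem:index}(b).
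Part (c) is obtained from \eqref{eq:scalar} by clearing denominators in the same way.
\end{proof}

\section{Formal factorization at a point}
\label{sec:3}

In this section $\partial=d/dt$ and $\theta=t\partial$.
We let $\mc K=\mb C((t))$, with $\bar t=t$,
and we denote by $\mc P=\bigcup_r\mb C((t^{1/r}))$ the field of Puiseux series.

\subsection{Preliminary computations}
\label{sec:3.1}

We will use the following classical result of the formal theory
of linear differential equations.

\begin{theorem}[{\cite[Ch.3]{vdPS03}}]\label{th:fabry}
Every element of $\mc K[\partial]$ of positive order
is divisible on the right, in $\mc P[\partial]$,
by $\partial-w$ for some $w\in\mc P$.
\end{theorem}

A non-zero $X\in\mc P[\partial]$ has a unique expansion
$X=t^ma(\theta)+\sum_{q>m}t^qa_q(\theta)$,
where $a\neq0$ and the $a_q$ are polynomials of bounded degree.
We call $t^ma(\theta)$ the \emph{initial term} of $X$.
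The initial term of a product is the product of the initial terms, which is given by
\begin{equation}\label{eq:product}
t^ma(\theta)\circ t^qb(\theta)=t^{m+q}a(\theta+q)b(\theta)\,.
\end{equation}

For each $k\in\mb Z$, the conjugation of $\mc K$ extends to $\mc P$ by
$$
\sigma_k\Big(\sum c_qt^q\Big)=\sum\bar c_q\,e^{2\pi ikq}\,t^q\,.
$$
This is an involution commuting with $\partial$,
so it defines an adjoint $*_k$ on $\mc P[\partial]$.
It fixes the elements $s^q:=e^{\pi ikq}t^q$, $q\in\mb Q$.
Note that $s=(-1)^kt$, so even $k$ correspond to the side $t>0$,
and odd $k$ to the side $t<0$.
Since $\theta^*=-\theta-1$, we have
\begin{equation}\label{eq:adjoint}
\big(s^ma(\theta)\big)^{*_k}=s^m\,\bar a(-\theta-m-1)\,,
\end{equation}
where $\bar a$ is the polynomial with conjugate coefficients.
In particular, if $X=X^{*_k}$ has initial term $s^ma(\theta)$,
then $a(\lambda)$ is real on the \emph{critical line} $\re\lambda=-\frac{m+1}2$.

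By a \emph{phase} we mean a finite sum $\eta=\sum_{q<-1}c_qt^q\in\mc P$.
We denote by $X\mapsto X_\eta$ the automorphism of $\mc P[\partial]$
which fixes $\mc P$ and sends $\partial$ to $\partial+\eta$.
If $\sigma_k\eta=-\eta$, it commutes with $*_k$.

\begin{definition}\label{def:formal}
A non-zero selfadjoint $H\in\mc K[\partial]$ is \emph{formally positive} if,
for every $k\in\mb Z$ and every phase $\eta$ with $\sigma_k\eta=-\eta$,
the initial term $s^ma(\theta)$ of $H_\eta$
satisfies $a\geq0$ on the critical line.
\end{definition}

\begin{lemma}\label{lem:formal}
Let $H\in\mc K[\partial]$ be non-zero and selfadjoint.
\begin{enumerate}[(a)]
\item
Assume that the coefficients of $H$ converge for $0<|t|<\delta$,
and that the form $\int\bar\varphi H\varphi\,dt$ is non-negative
on a subspace of finite codimension of $C_c^\infty((-\delta,\delta)\setminus\{0\})$.
Then $H$ is formally positive.
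\item
If $H$ is formally positive and $H=B^*GB$, with $B,G\in\mc K[\partial]$,
then $G$ is formally positive.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k,\eta,m,a$ be as in Definition \ref{def:formal},
and let $\lambda$ lie on the critical line.

For (a), we work on the side $s>0$ and interpret $s^q$ as a positive number.
Then $\eta$ is a purely imaginary function.
Hence there is a function $E$ with $E'=\eta E$ and $|E|=1$,
and $E^{-1}\circ H\circ E=H_\eta$.
For $\chi\in C_c^\infty(0,\infty)$, let $\varphi_\epsilon=E\,\chi(s/\epsilon)$.
As $\epsilon\to0$,
$$
\int\bar\varphi_\epsilon H\varphi_\epsilon\,dt
=\epsilon^{m+1}\Big(\int_0^\infty\bar\chi\,s^ma(\theta)\chi\,ds+o(1)\Big)\,.
$$
Take $\chi=s^\lambda g(L^{-1}\log s)$,
where $g\in C_c^\infty(\mb R)$ and $\int|g|^2=1$.
Then the integral on the right is $La(\lambda)+O(1)$ as $L\to\infty$.
If $a(\lambda)<0$, we fix $L$ for which it is negative,
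and choose a sequence $\epsilon\to0$ for which the $\varphi_\epsilon$
have disjoint supports.
We obtain an infinite dimensional space on which the form is negative definite,
contrary to the assumption.

For (b), note that $G$ is selfadjoint, since $B^*(G-G^*)B=0$.
Let $s^qb(\theta)$ and $s^jc(\theta)$ be the initial terms of $B_\eta$ and $G_\eta$.
By \eqref{eq:product} and \eqref{eq:adjoint}, we have $m=j+2q$ and
$$
a(\lambda)=\bar b(-\lambda-m-1)\,c(\lambda+q)\,b(\lambda)
=|b(\lambda)|^2\,c(\lambda+q)\,.
$$
The point $\lambda+q$ runs over the critical line of $G_\eta$,
and $b$ has finitely many zeros. Hence $c\geq0$ on that line.
\end{proof}

\subsection{Factorization of formally positive operators}
\label{sec:3.2}

\begin{lemma}\label{lem:factor}
Let $H\in\mc K[\partial]$ be formally positive, of positive order.
Then there exists $w\in\mc P$ such that, for every $k\in\mb Z$,
\begin{equation}\label{eq:twosided}
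(\partial+\sigma_kw)^{-1}\,H\,(\partial-w)^{-1}\in\mc P[\partial]\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $\partial-w_0$ be a right factor of $H$, given by Theorem \ref{th:fabry},
and let $\eta$ be the sum of the terms of $w_0$ with exponents less than $-1$.
Let $t^ma(\theta)$ be the initial term of $H_\eta$.
The right factor $\partial+\eta-w_0$ of $H_\eta$ has an initial term of the form
$t^{-1}(\theta-\alpha_0)$, so $a$ is not constant, by \eqref{eq:product}.
Let $\alpha$ be a root of $a$ with \emph{maximal real part}.
Since $a(\alpha+q)\neq0$ for $q>0$,
the equation $H_\eta y=0$ can be solved recursively by a series
$y=t^\alpha(1+\sum_{j\geq1}y_jt^{j/r})$. We let
$$
v=y'/y=\alpha t^{-1}+\dots\in\mc P\,,\qquad w=\eta+v\,.
$$
Here and below the dots stand for higher powers of $t$.
The remainder of the right division of an operator $X$ by $\partial-w$
is $(X_\eta y)/y$. In particular, $\partial-w$ is a right factor of $H$.

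Fix $k$. Applying $*_k$, we get $H=(\partial+\sigma_kw)F$
for some $F\in\mc P[\partial]$.
Let $g=(F_\eta y)/y$. We have to prove that $g=0$.
The operator $(\partial+\sigma_kw)\circ g$ is divisible on the right by $\partial-w$,
which means that
\begin{equation}\label{eq:flux}
g'+(w+\sigma_kw)g=0\,.
\end{equation}
Suppose that $g=ct^\mu+\dots$, with $c\neq0$.
Then $g'/g=\mu t^{-1}+\dots$, and \eqref{eq:flux} gives
$$
\sigma_k\eta=-\eta\,,\qquad \mu=-2\re\alpha\,.
$$
Hence $H_\eta=(\partial+\sigma_kv)F_\eta$.
The first factor has initial term $t^{-1}(\theta+\bar\alpha)$,
so $F_\eta$ has initial term $t^{m+1}b(\theta)$, where
$$
a(\lambda)=(\lambda+m+1+\bar\alpha)\,b(\lambda)\,.
$$
Thus $-m-1-\bar\alpha$ is a root of $a$,
and the maximality of $\re\alpha$ gives $\mu\leq m+1$.
On the other hand, $g=b(\alpha)t^{m+1}+\dots$.
Therefore $\mu=m+1$ and $b(\alpha)\neq0$.
It follows that $\alpha$ lies on the critical line
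and is a simple root of $a(\lambda)=(\lambda-\alpha)b(\lambda)$.
But, by formal positivity, the polynomial $e^{-\pi ikm}a$
is non-negative on this line, so it has no simple roots there.
This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:square}
If $H\in\mc K[\partial]$ is formally positive,
then $H=B^*B$ for some $B\in\mc K[\partial]$.
\end{proposition}
\begin{proof}
We use induction on the order.
If $H=ct^m+\dots$ has order $0$, then Definition \ref{def:formal},
with $\eta=0$ and $k=0,1$, says that $c>0$ and $m$ is even.
So $H$ is the square of a real Laurent series.

Let $H$ have positive order, and let $w$ be as in Lemma \ref{lem:factor}.
Let $\gamma$ be the $\mb C$-linear automorphism $t^q\mapsto e^{2\pi iq}t^q$ of $\mc P$.
It commutes with $\partial$, its fixed field is $\mc K$,
and $\gamma^j\sigma_{-j-l}=\sigma_0\gamma^l$.
Let $L_j=\partial-\gamma^jw$, and write $*$ for $*_0$.
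Applying $\gamma^j$ to \eqref{eq:twosided}, with $k=-j-l$, we get
\begin{equation}\label{eq:pairs}
(L_l^*)^{-1}HL_j^{-1}\in\mc P[\partial]\quad\text{ for all } j,l\in\mb Z\,.
\end{equation}
Let $B$ be the monic generator of the left ideal $\bigcap_j\mc P[\partial]L_j$,
which contains $H$.
It has positive order, and it is fixed by $\gamma$, so $B\in\mc K[\partial]$.
By \eqref{eq:pairs}, $(L_l^*)^{-1}H\in\mc P[\partial]B$ for every $l$. Hence
$$
HB^{-1}\in\bigcap_lL_l^*\,\mc P[\partial]=B^*\mc P[\partial]\,.
$$
So the fraction $G=(B^*)^{-1}HB^{-1}$ is a differential operator.
It is fixed by $\gamma$, and it has smaller order than $H$.
By Lemma \ref{lem:formal}(b) the inductive assumption applies to $G$.
\end{proof}

\subsection{Definite Gram matrices}
\label{sec:3.3}

The coefficients of $B$ in Proposition \ref{prop:square} may diverge.
In order to truncate them, we need a positivity statement
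which is stable under small perturbations.

Let $\Phi_n$ be the column of operators $(1,\partial,\dots,\partial^n)^T$.
A \emph{Gram matrix} of an operator $H$ is a Hermitian matrix of functions
$Q=(q_{ij})_{i,j=0}^n$ such that
$$
H=\Phi_n^*Q\Phi_n=\sum_{i,j}(-\partial)^i\circ q_{ij}\partial^j\,.
$$
We call a Hermitian matrix $Q$ over $\mc K$ \emph{definite}
if $U^*QU=\id+O(t)$ for some square matrix $U$ over $\mc K$.

\begin{lemma}\label{lem:definite}
Let $Q$ be definite.
\begin{enumerate}[(a)]
\item
For large $M$, every Hermitian matrix of the form $Q+O(t^M)$ is definite.
\item
If the entries of $Q$ converge, then there is $N$ such that
$Q(t)\geq t^{2N}\id$ for all small real $t\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is clear.
For (b), truncate $U$ to a matrix of Laurent polynomials with the same property.
Then $U^*QU\geq\frac12\id$ for small $t\neq0$, so $Q\geq\frac12\|U\|^{-2}\id$.
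\end{proof}

\begin{lemma}\label{lem:solve}
Let $\Gamma\in\Mat_{r\times r}\mc K$.
There is a constant $c$ such that, for all large $j$ and all $f\in t^j\mb C[[t]]^r$,
the equation $S'+\Gamma S=f$ has a solution $S\in t^{j-c}\mb C[[t]]^r$.
\end{lemma}
\begin{proof}
The operator $\partial+\Gamma$ is non-degenerate.
Take a fractional decomposition $(\partial+\Gamma)^{-1}=CL^{-1}$,
where $L$ is scalar, with initial term $t^ma(\theta)$.
If $j$ is large, $a$ has no integer roots greater than or equal to $j-m$.
So $LF=f$ can be solved recursively, with $F\in t^{j-m}\mb C[[t]]^r$.
The associated element $S=CF$ is the required solution.
\end{proof}

\begin{proposition}\label{prop:gram}
If $B\in\mc K[\partial]$ has order $n$,
then $B^*B$ has a definite Gram matrix of size $n+1$.
\end{proposition}
\begin{proof}
The case $n=0$ is obvious. For $n\geq1$, let $\Phi=\Phi_{n-1}$.
We can write $\partial\circ\Phi=A\Phi+eB$,
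with $A\in\Mat_{n\times n}\mc K$ and $e\in\mc K^n$.
For any Hermitian $S\in\Mat_{n\times n}\mc K$
we have $S'+\partial^*\circ S+S\partial=0$.
Multiplying by $\Phi^*$ on the left and by $\Phi$ on the right, we get
\begin{equation}\label{eq:null}
\Phi^*(S'+A^*S+SA)\Phi+B^*e^*S\Phi+\Phi^*SeB=0\,.
\end{equation}
By Lemma \ref{lem:solve}, for large $N$ the equation
$S'+A^*S+SA=t^{2N}\id$ has a solution $S=O(t^{2N-c})$,
with $c$ independent of $N$.
Replacing $S$ by $\frac12(S+S^*)$, we may assume that it is Hermitian.
Adding \eqref{eq:null} to $B^*B$ gives
$$
B^*B=(t^N\Phi)^*\big(\id-t^{-2N}See^*S\big)(t^N\Phi)
+(B+e^*S\Phi)^*(B+e^*S\Phi)\,.
$$
For large $N$ we have $t^{-2N}See^*S=O(t)$.
The column formed by $t^N\Phi$ and $B+e^*S\Phi$ equals $T\Phi_n$,
where $T$ is an invertible triangular matrix over $\mc K$.
Hence $B^*B$ has a Gram matrix of the form $T^*(\id+O(t))T$.
\end{proof}

\section{Scalar operators of finite index}
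\label{sec:4}

In order to treat $x=\infty$ like any other point, we let $x=\tan\tau$,
where $\tau$ runs over the circle $\mb T=\mb R/\pi\mb Z$.
Then $\mc V=\mb C(x)=\mb C(e^{2i\tau})$ and $\mc V[d/dx]=\mc V[d/d\tau]$.
Since $dx=|x+i|^2d\tau$, the automorphism $X\mapsto(x+i)X(x+i)^{-1}$
turns the adjoint with respect to $dx$ into the adjoint with respect to $d\tau$.
It preserves the order and the finiteness of the index.
So it suffices to prove \eqref{eq:scalar} for $d\tau$.

In this section $\partial=d/d\tau$, and adjoints and quadratic forms refer to $d\tau$.
For each $z\in\mb T$, the expansion in $t=\tau-z$ is an embedding $\mc V\subset\mc K$,
compatible with $\partial$ and with conjugation.

\subsection{Preliminary computations}
\label{sec:4.1}

Let $Z\subset\mb T$ be a set with $\nu$ elements.
We denote by $\mc O\subset\mc V$ the ring of functions
without poles on $\mb T\setminus Z$, and we let
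$$
\omega=\prod_{z\in Z}\sin^2(\tau-z)\in\mc O\,.
$$
Polynomials in $e^{2i\tau}$ have arbitrary finite jets at the points of $Z$,
and $\omega^{-1}\in\mc O$.
Hence any Laurent series, one for each $z\in Z$, can be approximated
simultaneously and to any order by an element of $\mc O$.
We call a Hermitian matrix over $\mc V$ \emph{non-negative}
if it is positive semidefinite outside a finite subset of $\mb T$.

\begin{lemma}\label{lem:gram}
Every selfadjoint $G\in\mc O[\partial]$ of order at most $2n$
has a Gram matrix of size $n+1$ over $\mc O$.
If the coefficients of $G$ are $O(t^M)$ at the points of $Z$,
this matrix can be taken to be $O(t^{M-c})$ there, with $c$ depending only on $n$.
\end{lemma}
\begin{proof}
Let $g\partial^k$ be the top term of $G$, so that $\bar g=(-1)^kg$.
Let $i=\lfloor k/2\rfloor$ and $G_1=\partial^i\circ g\,\partial^{k-i}$.
The operator $\frac12(G_1+G_1^*)$ has the same top term as $G$,
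and it has a Gram matrix whose entries are constant multiples of $g$.
Subtracting it from $G$ and repeating, we obtain a Gram matrix of $G$
whose entries are linear combinations of derivatives,
of order bounded in terms of $n$, of the coefficients of $G$.
\end{proof}

The next lemma is an algebraic form of the Poincar\'e inequality on short intervals.
These intervals lie between consecutive poles of $\tan k\tau$.

\begin{lemma}\label{lem:poincare}
For every $N\in\mb Z_+$ and every $\mu>0$, the operator
\begin{equation}\label{eq:K}
K=\partial^*\omega^N\partial+\omega^N-\mu\,\omega^{N+1}
\end{equation}
has a non-negative Gram matrix of size $2$ over $\mc V$.
\end{lemma}
\begin{proof}
For every real $\rho\in\mc V$, a Gram matrix of $K$ is
$$
\begin{pmatrix}
\omega^N-\mu\,\omega^{N+1}+\rho' & \rho\\
\rho & \omega^N
\end{pmatrix}\,.
$$
Take $\rho=\omega^{N+1}f$, where $f=\tan k\tau\in\mc V$ and $k$ is a positive integer.
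The determinant is then $\omega^{2N}D$, where
$$
D=1-\mu\omega+(N+1)\omega'f+k\omega(1+f^2)-\omega^2f^2\,.
$$
We have $0\leq\omega\leq1$ and $|\omega'|\leq2\nu\sqrt\omega$.
Hence $(N+1)|\omega'f|\leq1+(N+1)^2\nu^2\omega f^2$, and
$$
D\geq\omega\Big(k-\mu+\big(k-1-(N+1)^2\nu^2\big)f^2\Big)\,.
$$
This is non-negative for large $k$.
Since the last diagonal entry is positive outside $Z$, the claim follows.
\end{proof}

\subsection{From formal squares to rational sums of squares}
\label{sec:4.2}

\begin{theorem}\label{th:scalar}
For a non-zero selfadjoint $H\in\mc V[\partial]$
the following conditions are equivalent:
\begin{enumerate}[(i)]
\item
$H$ has finite index;
\item
at every $z\in\mb T$ we have $H=B_z^*B_z$ for some $B_z\in\mc K[\partial]$;
\item
$H$ has even order $2n$, and it is a sum of $n+1$ squares in $\mc V[\partial]$.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (iii) implies (i).
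By Lemma \ref{lem:formal}(a) and Proposition \ref{prop:square}, (i) implies (ii).

Assume (ii). Then $H$ has even order $2n$.
Write its leading coefficient as $(-1)^nh$.
Let $Z\subset\mb T$ consist of the zeros of $h$
and of the poles of the coefficients of $H$.
By (ii), the expansion of $h$ at any point has the form $\bar bb$,
so $h>0$ on $\mb T\setminus Z$.

First, we construct a Gram matrix which is positive near $Z$.
By Proposition \ref{prop:gram}, at each $z\in Z$ the operator $H$
has a definite Gram matrix $Q_z$ over $\mc K$.
Choose a Hermitian matrix $Q_1$ over $\mc O$
such that $Q_1=Q_z+O(t^M)$ at every $z\in Z$.
The coefficients of $H-\Phi_n^*Q_1\Phi_n$ are $O(t^{M-n})$ at these points.
Let $Q_2$ be the Gram matrix of this difference given by Lemma \ref{lem:gram}.
Then $Q=Q_1+Q_2$ is a Gram matrix of $H$ over $\mc O$.
If $M$ is large, it is definite at every $z\in Z$, by Lemma \ref{lem:definite}(a).
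By Lemma \ref{lem:definite}(b), there are $N\in\mb Z_+$
and an open neighborhood $\Omega$ of $Z$ such that
\begin{equation}\label{eq:near}
Q\geq\omega^N\id\quad\text{ on }\ \Omega\setminus Z\,.
\end{equation}

Next, we consider the compact set $\mb T\setminus\Omega$.
There $Q$ is continuous, $\omega$ is bounded below by a positive constant,
and $q_{nn}=h\geq2\epsilon$ for some $0<\epsilon\leq1$.
Let $\Pi=\diag(1,\dots,1,0)$, and
$$
Q_3=Q-\epsilon\,\omega^N\id+\tfrac12\,\epsilon\mu\,\omega^{N+1}\Pi\,.
$$
On $\mb T\setminus\Omega$ the last diagonal entry of $Q_3$ is at least $\epsilon$,
and its Schur complement is positive definite if $\mu$ is large.
On $\Omega\setminus Z$ we have $Q_3\geq0$ by \eqref{eq:near}.
So we can fix $\mu$ such that $Q_3$ is non-negative.
With $K$ as in \eqref{eq:K}, we have the identity
$$
H=\Phi_n^*Q_3\Phi_n
+\frac\epsilon2\Big(\omega^N+(\partial^n)^*\omega^N\partial^n
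+\sum_{i=0}^{n-1}(\partial^i)^*K\partial^i\Big)\,.
$$
By Lemma \ref{lem:poincare}, each summand has a non-negative Gram matrix
of size $n+1$. Hence $H$ has such a Gram matrix $Q_4$.

Finally, write $Q_4=T^*\diag(d_0,\dots,d_n)T$, with $T$ invertible over $\mc V$.
Each $d_j$ is a non-negative real rational function of $x$.
If it is non-zero, its real zeros and poles have even order,
and the other ones come in conjugate pairs.
So $d_j=\bar g_jg_j$ for some $g_j\in\mc V$.
Letting $C_j=g_j(T\Phi_n)_j$, we get $H=\sum_{j=0}^nC_j^*C_j$.
\end{proof}

This proves \eqref{eq:scalar}, and completes the proof of Theorem \ref{th:main}.

\section{Universal enveloping algebras}
\label{sec:5}

Let $\mf g$ be a finite dimensional real Lie algebra,
and let $U(\mf g)$ be its complex enveloping algebra,
with the involution $X^*=-X$ for $X\in\mf g$.
A selfadjoint element of $U(\mf g)$ is \emph{positive}
if it is non-negative on the smooth vectors of every irreducible unitary
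representation of the corresponding simply connected Lie group.
We say that \emph{Artin's theorem holds for} $\mf g$
if every positive $H$ satisfies \eqref{eq:artin}
with $B,C_j\in U(\mf g)$ and $B\neq0$.

\subsection{The $ax+b$ group}
\label{sec:5.1}

\begin{proposition}\label{prop:axb}
Artin's theorem holds for the non-abelian Lie algebra of dimension $2$.
\end{proposition}
\begin{proof}
The formula $\varphi(x)\mapsto a^{1/2}e^{ibx}\varphi(ax)$ defines
irreducible unitary representations of the $ax+b$ group
on $L^2(0,\infty)$ and on $L^2(-\infty,0)$.
In both of them a basis of $\mf g$ acts by $ix$ and $x\partial+\frac12$.
The ordered monomials in these two operators are linearly independent,
so we get an embedding $U(\mf g)\subset\mc A$ compatible with the involutions.
The skewfield of fractions of the Ore domain $U(\mf g)$ contains $x$ and $\partial$,
hence it is $\mb C(x)(\partial)$.
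A positive $H$ is non-negative on $\mc T_{\{0\}}$.
By Theorem \ref{th:main}(a) it is a sum of squares in this skewfield,
and it remains to take a common right denominator $B\in U(\mf g)$.
\end{proof}

\subsection{The group of motions of $\mb R^3$}
\label{sec:5.2}

Let $\mf g=\mf{so}_3\ltimes\mb R^3$.
The algebra $U(\mf g)$ has selfadjoint generators $J_k,P_k$, $k=1,2,3$, with relations
$$
[J_j,J_k]=i\sum_l\varepsilon_{jkl}J_l\,,\qquad
[J_j,P_k]=i\sum_l\varepsilon_{jkl}P_l\,,\qquad
[P_j,P_k]=0\,.
$$
The elements $P\cdot P$ and $P\cdot J$ are selfadjoint and central.

\begin{theorem}\label{th:euclid}
The element $H=(P\cdot J)^2\big(4(P\cdot J)^2-P\cdot P\big)$ is positive,
but $B^*HB$ is not a sum of squares for any non-zero $B\in U(\mf g)$.
Hence Artin's theorem fails for $\mf g$.
\end{theorem}
\begin{proof}
By Mackey's theorem on semidirect products (see \cite[Ch.6]{Fol95}),
an irreducible unitary representation of $SU(2)\ltimes\mb R^3$
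is either trivial on $\mb R^3$,
or induced from a character of $U(1)\ltimes\mb R^3$.
In the first case $H$ acts by $0$.
In the second case the character is given by a momentum $(0,0,r)$, with $r>0$,
and by an eigenvalue $h\in\frac12\mb Z$ of $J_3$.
Then $P\cdot P=r^2$ and $P\cdot J=rh$, so $H$ acts by the scalar
\begin{equation}\label{eq:value}
r^4h^2(4h^2-1)\,,
\end{equation}
which is non-negative. Hence $H$ is positive.

Let $X$ be the unit sphere in $\mb R^3$ with the point $(0,0,-1)$ removed.
For arbitrary real $r$ and $h$, consider the following symmetric operators
on $C_c^\infty(X)$, where $n\in X$ (cf. \cite{LM62}):
$$
P=rn\,,\qquad J=-i\,n\times\nabla+hf(n)\,,\qquad
f(n)=\Big(\frac{n_1}{1+n_3}\,,\,\frac{n_2}{1+n_3}\,,\,1\Big)\,.
$$
A direct computation shows that they satisfy the above relations.
So they define a representation $\pi_{r,h}$ of $U(\mf g)$,
compatible with the involution.
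Since $n\cdot f(n)=1$, the element $H$ again acts by \eqref{eq:value}.

Suppose that $B^*HB$ is a sum of squares.
For $r>0$ and $0<h<\frac12$ the scalar \eqref{eq:value} is negative,
which forces $\pi_{r,h}(B)=0$.
The coefficients of the differential operator $\pi_{r,h}(B)$
are polynomials in $r$ and $h$, so they vanish identically.
Assume that $B\neq0$, and let $b(P,J)$ be its top homogeneous symbol, of degree $m$.
Filter the operators by the sum of the order and of the degree in $r,h$.
The symbol of degree $m$ of $\pi_{r,h}(B)$ is
$$
b\big(rn,\ n\times\xi+hf(n)\big)\,,\qquad \xi\perp n\,.
$$
Since $n\cdot f(n)=1$, the arguments of $b$ fill a set
with non-empty interior in $\mb R^6$.
Therefore $b=0$, a contradiction.
\end{proof}

\end{document}
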